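\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\calH}{\mathcal H}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\M}{\mathbf M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1: }}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Uniqueness and continuity of minimizers of general least gradient problems in all dimensions}
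\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that minimizers of the general least gradient problem
\[
\inf_{u\in BV_f(\Omega)}\int_\Omega\varphi(x,Du)
\]
are unique and continuous in every dimension when $\varphi$ is uniformly elliptic and $C^{1,1}$ and the complement of $\Omega$ is connected. This answers a question of Jerrard, Moradifam and Nachman. We also find the exact regularity in $x$ that is needed: both conclusions hold for all weights $\varphi=a(x)|\xi|$ whose gradient has modulus of continuity $\omega$ if and only if $\int_0 ds/\sqrt{s\omega(s)}=\infty$. The main step is a strong maximum principle for possibly singular boundaries minimizing an anisotropic area. Further results cover integrands that are not differentiable in $\xi$, and give optimal H\"older and Lipschitz estimates.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set. Throughout, $\varphi:\Omega\times\R^n\to\R$ is continuous and has the following two properties.

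\medskip
($C_1$) For some $\alpha>0$ we have $\alpha|\xi|\le\varphi(x,\xi)\le\alpha^{-1}|\xi|$ for all $x,\xi$.

\smallskip
($C_2$) Each function $\varphi(x,\cdot)$ is a norm.

\medskip
\noindent We write $\varphi(x,Du)$ for the measure $\varphi(x,\frac{dDu}{d|Du|})|Du|$, and $P_\varphi(E;A):=\int_A\varphi(x,D\chi_E)$. For $f\in C(\partial\Omega)$ we study the problem
\begin{equation}\label{P}
\inf_{u\in BV_f(\Omega)}\int_\Omega\varphi(x,Du),
\end{equation}
where
\[
BV_f(\Omega):=\Big\{u\in BV(\Omega):\ \lim_{r\to0}\ \esssup_{y\in\Omega,\,|y-z|<r}|u(y)-f(z)|=0\ \text{ for all }z\in\partial\Omega\Big\}.
\]

Jerrard, Moradifam and Nachman \cite{JMN} showed that \eqref{P} has a minimizer when $\Omega$ satisfies a barrier condition. For Lipschitz domains with connected boundary they proved uniqueness under two more hypotheses. Their condition $C_3$ says that $\varphi$ is uniformly elliptic and belongs to $W^{2,\infty}_{loc}$ away from $\xi=0$. Their condition $C_4$ bounds all third derivatives of $\varphi$ except $D_x^3\varphi$. Under the same hypotheses they proved continuity for $n\le3$, and asked whether a minimizer can be discontinuous when $n\ge4$.

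We show that it cannot, and we weaken the hypotheses. A {\em modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ that vanishes only at $0$. Given an open set $U\subset\Omega$, a modulus $\omega$ and constants $\lambda,L>0$, consider the following conditions, for all $x,y$ such that the segment $[x,y]$ lies in $U$.

\medskip
($H_1$) The function $\xi\mapsto\varphi(x,\xi)-\lambda|\xi|$ is convex.

\smallskip
($H_2$) The function $\xi\mapsto\varphi(x,\xi)-\varphi(y,\xi)$ is Lipschitz with constant $L|x-y|$.

\smallskip
($H_3$) $\varphi$ is semiconcave in $x$ with modulus $\omega$: for $0\le t\le1$ and $|\xi|=1$,
\[
t\varphi(x,\xi)+(1-t)\varphi(y,\xi)-\varphi(tx+(1-t)y,\xi)\le L\,t(1-t)\,|x-y|\,\omega(|x-y|).
\]

($H_4$) The function $\xi\mapsto L|\xi|-\varphi(x,\xi)$ is convex.

\medskip
\noindent These conditions hold {\em locally} if they hold in every $U\subset\subset\Omega$, with $\lambda$ and $L$ depending on $U$. Condition $C_3$ alone implies that $H_1$--$H_4$ hold locally with $\omega(s)=s$. Conditions $H_1$--$H_3$ do not require $\varphi$ to be differentiable in either variable.

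Here is our main result. Its hypothesis on $\Omega$ holds whenever $\partial\Omega$ is connected, and an example in \cite{JMN} shows that it cannot be omitted.

\begin{theorem}\label{T.main}
Let $n\ge2$, and let $\Omega\subset\R^n$ be bounded and open, with $\R^n\setminus\Omega$ connected. Assume one of the following.
\begin{enumerate}
\item[(a)] $H_1$--$H_4$ hold locally, and
\begin{equation}\label{Osg}
\int_0^1\frac{ds}{\sqrt{s\,\omega(s)}}=\infty.
\end{equation}
\item[(b)] $H_1$--$H_3$ hold locally, and $\int_0^1ds/\omega(s)=\infty$.
\item[(c)] $\varphi$ is independent of $x$, and its unit ball is strictly convex.
\end{enumerate}
Then every minimizer of \eqref{P} is continuous in $\overline\Omega$. If $u_1,u_2$ are minimizers with boundary data $f_1,f_2\in C(\partial\Omega)$, then
\[
|u_1-u_2|\le\sup_{\partial\Omega}|f_1-f_2|,\qquad\text{and}\qquad u_1\le u_2\ \text{ if }\ f_1\le f_2 .
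\]
In particular \eqref{P} has at most one minimizer.
\end{theorem}

Case (a) rests on a local statement about $\varphi$-area minimizing sets (see Definition \ref{D.min}).

\begin{theorem}[Strong maximum principle]\label{T.smp}
Let $\Omega\subset\R^n$ be open. Assume that $H_1$--$H_4$ hold locally and that \eqref{Osg} holds. If $E\subset F$ are $\varphi$-area minimizing in $\Omega$ and $x_0\in\partial E\cap\partial F\cap\Omega$, then $E=F$ in a neighbourhood of $x_0$.
\end{theorem}

The point $x_0$ may be singular for both boundaries. For the area functional of a smooth Riemannian metric this is Simon's theorem \cite{Si}. Its proof uses tangent cones, and so the monotonicity formula, which is not available for general $\varphi$. Singular points do occur for smooth elliptic integrands as soon as $n=4$ \cite{Mo}.

When $\omega$ is linear, a minimizer is as regular inside $\Omega$ as it is at the boundary.

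\begin{theorem}\label{T.mod}
Let $\Omega$ be a bounded Lipschitz domain with connected boundary, and let $H_1$--$H_3$ hold in $\Omega$ with $\omega(s)=s$. Suppose that $u$ minimizes \eqref{P}, and that $|u(x)-f(z)|\le\rho(|x-z|)$ for all $x\in\Omega$ and $z\in\partial\Omega$, with $\rho$ nondecreasing. Then
\[
|u(x)-u(y)|\le2\rho(C|x-y|)\qquad\text{for all }x,y\in\Omega,
\]
where $C$ depends only on $n,\alpha,\lambda,L$ and $\Omega$.
\end{theorem}

\begin{corollary}\label{C.holder}
Let $\Omega$ be a bounded domain with connected $C^2$ boundary, and let $\varphi\in C^2(\overline\Omega\times(\R^n\setminus\{0\}))$ satisfy $H_1$ in $\Omega$. Suppose that $d:=\dist(\cdot,\R^n\setminus\Omega)$ satisfies $\dv\big(\varphi_\xi(x,Dd)\big)<0$ on $\partial\Omega$. Let $f$ be the restriction of a function in $C^{0,s}(\R^n)$ with $0<s\le1$, or in $C^{1,s-1}(\R^n)$ with $1<s\le2$. Then any minimizer of \eqref{P} belongs to $C^{0,s/2}(\overline\Omega)$.
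\end{corollary}

The exponent is optimal, as one sees from $\varphi=|\xi|$ and $u=(1-x_1)^{s/2}$ in the unit ball.

The weighted least gradient problem
\begin{equation}\label{W}
\inf_{u\in BV_f(\Omega)}\int_\Omega a|Du|
\end{equation}
arises in conductivity imaging, where $a$ is the magnitude of a measured current density. In \cite{JMN} uniqueness is proved for $a\in C^{1,1}$ and disproved for $a\in C^{1,\gamma}$, $\gamma<1$. Semiconcave functions are locally Lipschitz \cite[Theorem 2.1.7]{CS}, so Theorem \ref{T.main}(a) has the following consequence.

\begin{theorem}\label{T.weight}
Let $\Omega$ be as in Theorem \ref{T.main}, and let $a$ be bounded above and away from zero. Suppose that $a$ is locally semiconcave with a modulus $\omega$ that satisfies \eqref{Osg}; for example, $Da$ may have modulus of continuity $\omega$. Then all conclusions of Theorem \ref{T.main} hold for \eqref{W}.
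\end{theorem}

The same is true for $\varphi=a(x)(\sigma_0(x)\xi\cdot\xi)^{1/2}$, if the symmetric matrix $\sigma_0$ is bounded and uniformly positive, and $Da$ and $D\sigma_0$ have modulus $\omega$. Condition \eqref{Osg} is the exact threshold.

\begin{proposition}\label{P.counter}
Let $n\ge2$, let $\Omega$ be the unit ball, and let $\omega$ be any modulus for which \eqref{Osg} fails. There are a positive $a\in C^1(\overline\Omega)$, whose gradient has modulus of continuity $C\omega$, and an $f\in C(\partial\Omega)$, such that \eqref{W} has infinitely many minimizers that are discontinuous.
\end{proposition}

For instance, if $\omega(s)=s\log^p(1/s)$ near $0$, then uniqueness and continuity hold precisely when $p\le2$. We do not know whether \eqref{Osg} is still sufficient without $H_4$. In that case we need the stronger condition in (b), which allows $p\le1$.

We now compare with earlier work. For $\varphi=|\xi|$, uniqueness, continuity and H\"older estimates go back to Sternberg, Williams and Ziemer \cite{SWZ}. For Riemannian integrands, continuity is noted in \cite{JMN} for $n\le7$. Zuniga \cite{Zu} obtained continuous minimizers of \eqref{W} in all dimensions, for $a\in C^2$ and under the barrier condition, by means of \cite{Si}. In the plane, G\'orny \cite{Go} treated strictly convex norms independent of $x$, and Dweik and G\'orny \cite{DG} studied Sobolev regularity for \eqref{W}. The uniqueness proof of \cite{JMN} depends on the partial regularity theorem of \cite{SSA}. Figalli \cite{Fi} extended that theorem to $C^{1,1}$ integrands, but partial regularity does not by itself exclude contact at singular points.

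Our proofs use no regularity theory beyond density estimates. As in \cite{SWZ,JMN}, the task is to separate two nested minimizing sets $E\subset F$. We show that $\delta=\dist(\cdot,E)$ satisfies a Caccioppoli inequality on $\partial F$, and then apply De Giorgi's method. Several ingredients have isotropic predecessors. Lemma \ref{L.Z} is a form of the Laplacian comparison for the distance from a minimal boundary, for which see Mondino and Semola \cite{MS}. Distance functions also appear in Ilmanen's maximum principle \cite{Il}. Elliptic theory on minimizing boundaries, and the derivation of a Poincar\'e inequality by compactness, are due to Bombieri and Giusti \cite{BG}. Condition \eqref{Osg} is the one found by V\'azquez \cite{Va} for $\Delta w\le\omega(w)$. Our counterexample adapts the calibration argument of \cite{JMN}.

Section 2 collects facts about minimizing sets, and Section 3 proves the Caccioppoli inequality. Theorem \ref{T.smp} is proved in Section 4. Section 5 contains the proofs of Theorems \ref{T.main} and \ref{T.mod} and of Corollary \ref{C.holder}, and Section 6 the counterexample.

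\section{Preliminary results}

In Sections 2--4, $\Omega$ is any open set unless we say otherwise. We put $N:=n-1$. Positive constants $c,C$ may change from line to line. They depend only on $n,\alpha,\lambda,L,\omega$ unless other dependence is stated. By concavity, $s/\omega(s)$ is nondecreasing and $s\le C\omega(s)$ for $s\le1$.

\begin{definition}\label{D.min}
A set $F\subset\Omega$ of locally finite perimeter is {\em $\varphi$-area minimizing}, or just {\em minimizing}, in $\Omega$ if $P_\varphi(F;W)\le P_\varphi(F';W)$ whenever $W$ is open and $F\Delta F'\subset\subset W\subset\subset\Omega$.
\end{definition}

We always use the open representative of $F$, consisting of the points that have a neighbourhood contained in $F$ up to a null set. From now on $\partial F$ is its boundary relative to $\Omega$. We write $\mu=\mu_F:=|D\chi_F|$, so that $\partial F=\spt\mu$. We denote by $\nu_F$ the outer normal and by $\nabla^F$ the tangential gradient on the reduced boundary $\partial^*F$. By $C_2$, if $F$ is minimizing then so is its complement $\Omega\setminus\overline F$.

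The following facts are standard. Their proofs use only $C_1$, $C_2$ and continuity; see \cite[Section 2]{DM}, \cite[Chapter 21]{Ma}, \cite{BDG} and \cite[Section 2]{JMN}.

\medskip
(F1) If $F$ is minimizing, $x\in\partial F$ and $B(x,r)\subset\Omega$, then
\[
|B(x,r)\cap F|\ge cr^n,\qquad |B(x,r)\setminus F|\ge cr^n,\qquad cr^N\le\mu(B(x,r))\le Cr^N .
\]
Moreover $\calH^N(\partial F\setminus\partial^*F)=0$. The same holds for $r\le c$ if $F$ is only {\em $\tau$-minimizing} with $\tau\le1$. This means that $\tau|F\Delta F'|$ is added on the right in Definition \ref{D.min}.

\smallskip
(F2) If $F_j$ is $\varphi_j$-area minimizing and $\varphi_j\to\varphi$ locally uniformly, then a subsequence converges in $L^1_{loc}$ to a $\varphi$-area minimizing set $F$. Along it, $\varphi_j(x,D\chi_{F_j})\rightharpoonup\varphi(x,D\chi_F)$, and $\partial F$ is exactly the set of limits of sequences $x_j\in\partial F_j$.

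\smallskip
(F3) If $u$ minimizes $\int\varphi(x,Du)$ under compactly supported perturbations, then every set $\{u>t\}$ is minimizing. If $F$ is minimizing, then $\chi_F$ minimizes $\int\varphi(x,Du)$ under all compactly supported $BV$ perturbations. Finally, $P_\varphi(E\cap F;W)+P_\varphi(E\cup F;W)\le P_\varphi(E;W)+P_\varphi(F;W)$.

\medskip
Let $T$ be the $N$-current given by the oriented boundary of $F$ in $\Omega$, and let $g$ be Lipschitz. We write $T_s$ for the restriction of $T$ to $\{g<s\}$, and
\[
m(s):=\mu(\{g<s\}),\qquad p(s):=\M(\partial T_s),
\]
where $\M$ is the mass in $\Omega$. By slicing theory \cite[\S28]{Si2}, $T_s$ is locally an integral current for a.e.\ $s$, and
\begin{equation}\label{coarea}
\int\vartheta(s)p(s)\,ds=\int\vartheta(g)\,|\nabla^Fg|\,d\mu\qquad\text{for Borel functions }\vartheta\ge0.
\end{equation}
Also $\operatorname{curl}(g\,\nu_F\mu)=(\nabla^Fg\wedge\nu_F)\,\mu$ in the sense of distributions, as one sees by mollifying $g$.

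\begin{lemma}\label{L.iso}
Let $F$ be minimizing in $\Omega$, and let $\partial F\cap\{g<t\}$ lie in a compact set $K\subset\Omega$. Assume that either (i) $K$ is a closed ball, or (ii) $\Omega$ is bounded and $\R^n\setminus\Omega$ is connected. Then
\begin{equation}\label{iso}
p(s)\ge c_0\,m(s)^{1-1/N}\qquad\text{for a.e. $s<t$ such that }m(s)>0 .
\end{equation}
In case (i), $c_0$ depends only on $n$ and $\alpha$. In case (ii), $\mu(K)\le1/c_0$, and $c_0$ depends also on $\Omega$ and $K$. If $\Omega$ is a Lipschitz domain, it does not depend on $K$.
\end{lemma}

\pf Write $p=p(s)$. If $N\ge2$, the Federer--Fleming isoperimetric theorem \cite[4.2.9, 4.2.10]{Fe} gives an integral current $S$ with $\partial S=\partial T_s$ and $\M(S)\le Cp^{N/(N-1)}$, supported within distance $Cp^{1/(N-1)}$ of $K$. If $N=1$ we may assume $p<1$. Then $\partial T_s=0$, and we take $S=0$.

In case (i), project $S$ onto $K$. In case (ii), $\mu(K)$ is bounded by (F1), so we may assume that $p$ is small, and then $\spt S\subset\Omega$. In both cases the cycle $T_s-S$ is the boundary of the $n$-current defined by some compactly supported $w\in BV(\R^n;\Z)$. This function is locally constant off $\spt(T_s-S)$. The sets $\R^n\setminus K$ in case (i) and $\R^n\setminus\Omega$ in case (ii) are connected and unbounded, so $\spt w\subset\subset\Omega$. The function $\chi_F-w$ has boundary current $T-T_s+S$. Comparing it with $\chi_F$ gives $\alpha m(s)\le\alpha^{-1}\M(S)$, and \eqref{iso} follows.

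Suppose in case (ii) that $\Omega$ is Lipschitz. Remove from $F$ an exhausting sequence of subdomains of bounded perimeter. Minimality then gives $\mu(\Omega)\le C(\alpha,\Omega)$. Using a bi-Lipschitz collar of $\partial\Omega$, we can map a fixed neighbourhood of $\overline\Omega$ into a compact subset of $\Omega$, leaving $K$ fixed, with Lipschitz constant independent of $K$. Replace $S$ by its image under this map. Then neither the smallness required of $p$ nor the final constant depends on $K$. \eop

\section{The distance between minimizing sets}

Let $E\neq\emptyset$ be minimizing in $\Omega$, and put $\delta:=\dist(\cdot,E)$. We first construct a vector field that almost calibrates the level sets of $\delta$.

\begin{lemma}\label{L.Z}
Let $H_1$--$H_3$ hold in $U$. Put $\delta_0:=\min\{1,\lambda/(4L)\}$ and
\[
V:=\{x:\ 0<\delta(x)<\delta_0,\ \ \overline{B(x,3\delta(x))}\subset U\}.
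\]
On every open $V'\subset\subset V$ there is a measurable vector field $Z$ with $|Z|\le C$ and
\begin{equation}\label{Zdiv}
\dv Z\le C\omega(\delta)\qquad\text{in the sense of distributions,}
\end{equation}
such that for a.e.\ $x$, with $\nu:=D\delta(x)$, and for all unit vectors $\xi$,
\begin{equation}\label{Zlow}
Z\cdot\nu=\varphi(x,\nu),\qquad\varphi(x,\xi)-Z\cdot\xi\ge\tfrac\lambda4|\xi-\nu|^2-C\delta^2 .
\end{equation}
If $H_4$ holds too, then
\begin{equation}\label{Zup}
\varphi(x,\xi)-Z\cdot\xi\le C(|\xi-\nu|^2+\delta^2).
\end{equation}
\end{lemma}

\pf In Steps 1--3 we assume that $\varphi$ is smooth away from $\xi=0$, but only that $E$ is $\tau$-minimizing. We prove the lemma with $\tau+C\omega(\delta)$ on the right of \eqref{Zdiv}.

{\em Step 1: definition of $Z$.} For $0<s<\delta_0$ and $|e|=1$ put
\[
\calZ(x,s,e):=\varphi_\xi(x-se,e)+\big(\varphi(x,e)-\varphi(x-se,e)\big)e ,
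\]
and let $Z:=\calZ(x,\delta,\nu)$. Write $y:=x-\delta\nu\in\partial E$ and $q(\xi):=\varphi(x,\xi)-\varphi(y,\xi)$. Then
\[
\varphi(x,\xi)-Z\cdot\xi=\big[\varphi(y,\xi)-\varphi_\xi(y,\nu)\cdot\xi\big]+\big[q(\xi)-q(\nu)\,\nu\cdot\xi\big].
\]
Let $|\xi|=1$. The first bracket is at least $\frac\lambda2|\xi-\nu|^2$ by $H_1$, and at most $\frac L2|\xi-\nu|^2$ under $H_4$. By $H_2$ the second has absolute value at most $2L\delta|\xi-\nu|$. This proves \eqref{Zlow} and \eqref{Zup}. Conditions $H_1$ and $H_2$ also give, for unit vectors $e,e'$,
\begin{equation}\label{mono}
\big(\calZ(x,s,e)-\calZ(x,s,e')\big)\cdot(e-e')\ge(\lambda-2Ls)|e-e'|^2\ge0 .
\end{equation}

{\em Step 2: the singular part of $\dv Z$.} On $V$ the function $\delta$ is locally the sum of a concave and a smooth function. Hence $\nu\in BV_{loc}$, and the singular part of $D\nu$ is a nonpositive symmetric matrix-valued measure. We apply the $BV$ chain rule \cite[Theorem 3.96]{AFP}.

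On the jump set, with normal $\mathbf n$, the vector $\nu^+-\nu^-$ is a negative multiple of $\mathbf n$. So $(Z^+-Z^-)\cdot\mathbf n\le0$ by \eqref{mono}. The Cantor part of $D\nu$ is $-S|D^c\nu|$ with $S\ge0$, and $S\nu=0$ because $|\nu|=1$. The infinitesimal form of \eqref{mono} gives $\tr(\calZ_eS)\ge0$. Thus the singular part of $\dv Z$ is nonpositive.

{\em Step 3: the absolutely continuous part.} By Alexandrov's theorem, at a.e.\ $x$ the function $\delta$ has a second order Taylor expansion with Hessian $M=\nabla\nu(x)$, and $M\nu=0$. Let $M_1,\dots,M_n$ be the eigenvalues of $M$. Since $\nabla y=I-\nu\otimes\nu-\delta M$ and $\nu\cdot\varphi_{\xi x_j}(y,\nu)=\varphi_{x_j}(y,\nu)$, the density of $\dv Z$ at $x$ is
\begin{multline}\label{divZ}
\Big[\varphi_{\xi\xi}(y,\nu):M+\sum_i\varphi_{x_i\xi_i}(y,\nu)\Big]
+\big(\varphi_x(x,\nu)-\varphi_x(y,\nu)\big)\cdot\nu\\
-\delta\,\varphi_{x\xi}(y,\nu):M+q(\nu)\tr M .
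\end{multline}
Since $x-y=\delta\nu$, the second term is at most $2L\omega(\delta)$ by $H_3$. By $H_2$ the last two terms add up to at most $2L\delta\sum_i|M_i|$.

To estimate the bracket, we touch $E$ from outside at $y$. Fix $x$, so that $\delta=\delta(x)$ is now a number, and put
\[
Q:=M(I+\delta|M|)^{-1},\qquad e(w):=\frac{\nu+Qw}{|\nu+Qw|}=\nu+Qw-\tfrac12|Qw|^2\nu+O(|w|^3).
\]
Here $|M|=(M^2)^{1/2}$. If $y+w\in E$, then $\dist(y+w+\delta e(w),E)\le\delta$. Expanding the distance function at $x$, we get
\[
\nu\cdot w+\tfrac12Hw\cdot w\le o(|w|^2),\qquad H:=(I+\delta Q)M(I+\delta Q)-\delta Q^2 .
\]
If $Q_i=M_i/(1+\delta|M_i|)$, the eigenvalues of $H$ are
\[
M_i+2\delta M_iQ_i-\delta Q_i^2(1-\delta M_i)\ \ge\ M_i+\delta M_iQ_i .
\]
For $\eta>0$ let $\psi(y+w):=\nu\cdot w+\frac12Hw\cdot w-\eta|w|^2$ and $X:=\varphi_\xi(\cdot,D\psi)$. In a small ball about $y$ we have $\psi(y+w)\le-\frac\eta2|w|^2$ on $E$. Let $G$ be the part of $E\cap\{\psi>-\e\}$ in this ball. It has positive measure and shrinks to $y$ as $\e\to0$. We have $X\cdot\xi\le\varphi(\cdot,\xi)$, with equality for $\xi=D\psi$. So for a.e.\ small $\e$ the divergence theorem gives, with perimeters taken in the ball,
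\[
\int_G\dv X\le P_\varphi(E)-P_\varphi(E\setminus G)\le\tau|G| .
\]
Hence $\dv X(y)\le\tau$. Letting $\eta\to0$, we obtain $\varphi_{\xi\xi}(y,\nu):H+\sum_i\varphi_{x_i\xi_i}(y,\nu)\le\tau$. Now $H-M\ge\delta MQ\ge0$ and $(H-M)\nu=0$. By $H_1$, the bracket in \eqref{divZ} is therefore at most $\tau-\lambda\delta\sum_iM_iQ_i$. Thus \eqref{divZ} is at most
\[
\tau+2L\omega(\delta)+\delta\sum_i|M_i|\Big(2L-\frac{\lambda|M_i|}{1+\delta|M_i|}\Big).
\]
Since $\delta\le\lambda/(4L)$, the terms with $|M_i|\ge4L/\lambda$ are nonpositive. The others contribute at most $C\delta\le C\omega(\delta)$.

{\em Step 4: approximation.} Choose open sets $W\subset\subset W'\subset\subset U$ such that $W$ contains $\overline{B(x,2\delta(x))}$ for all $x\in\overline{V'}$. Mollify $\varphi$ in $x$, and average it in $\xi$ against smooth densities on $SO(n)$ that concentrate at the identity. This gives integrands $\varphi_j$ that are smooth away from $\xi=0$ and satisfy the hypotheses in $W'$ with the same constants. Moreover $|\varphi_j-\varphi|\le\e_j\varphi$ in $W'$, with $0<\e_j\to0$.

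Let $\tau_j:=\sqrt{\e_j}$. Let $E_j$ minimize $P_{\varphi_j}(E';W')+\tau_j|E'\Delta E|$ among the sets $E'$ that agree with $E$ outside $W$. Then $E_j$ is $\tau_j$-minimizing for $\varphi_j$ in $W$. Since $P_\varphi(E_j;W')\ge P_\varphi(E;W')$, comparison with $E$ gives
\[
\tau_j|E_j\Delta E|\le2\e_jP_\varphi(E;W').
\]
So $E_j\to E$ in measure. By (F1), $\delta_j:=\dist(\cdot,E_j\cap W)\to\delta$ uniformly on $V'$. Nearest points converge wherever the limit is unique, so $D\delta_j\to D\delta$ a.e.\ in $V'$. Let $Z_j$ be the fields given by Steps 1--3. The relations \eqref{Zdiv}--\eqref{Zup} are affine in $Z$, so any weak-$*$ limit of $Z_j$ satisfies them. \eop

We can now prove the Caccioppoli inequality.

\begin{proposition}\label{P.energy}
Let $H_1$--$H_3$ hold in $U$. There is a constant $t_0>0$ with the following property. Let $E\subset F$ be minimizing in $\Omega$, let $0<t\le t_0$ and $0\le\kappa\le t_0$, and let $\kappa=0$ unless $H_4$ holds in $U$. Put
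\[
g(x):=\delta(x)+\kappa|x-x_0|,\qquad K:=\{x\in\Omega\setminus F:\ g(x)\le t\},
\]
where $x_0\in\R^n$. Suppose that $K$ is bounded and that $B(x,4t)\subset U$ for all $x\in K$. Then, with $\mu=\mu_F$,
\begin{equation}\label{energy}
\int(t-g)_+|\nabla^Fg|^2\,d\mu\le C\big(\kappa^2+t\omega(t)\big)\int(t-g)_+\,d\mu .
\end{equation}
\end{proposition}

\pf The set $K$ is compact. Let $h$ be the product of $(t-g)_+$ with a cutoff function that equals $1$ near $K$ and is compactly supported in $U$. Put $G:=\{x\in\Omega\setminus\overline F:g<t\}$ and $\beta^2:=\kappa^2+t\omega(t)$. Comparing $\chi_F$ with $\chi_F+h\chi_{\Omega\setminus F}$ gives
\begin{equation}\label{e1}
\int h\,\varphi(x,\nu_F)\,d\mu\le\int_G\varphi(x,Dg)\,dx .
\end{equation}

The boundary of $F$ may touch that of $E$, where $Z$ is not defined, so we approximate $F$ from outside. Let $v_\e$ be the standard mollification of $\chi_F$. By (F1) there is $\sigma\in(0,1)$ such that $v_\e\ge2\sigma$ on $\overline F\cap\spt h$ for small $\e$. Put $\psi_\e:=(1-v_\e/\sigma)_+$. Then $h\psi_\e$ has compact support in $V$ if $t_0<\delta_0$. Also $\psi_\e\to\chi_{\Omega\setminus F}$ in $L^1_{loc}$, and
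\begin{equation}\label{e2}
D\psi_\e\rightharpoonup\nu_F\mu,\qquad|D\psi_\e|\rightharpoonup\mu,\qquad\varphi(x,D\psi_\e)\rightharpoonup\varphi(x,\nu_F)\mu .
\end{equation}
To check the last limit, note that
\[
\sigma\varphi(x,D\psi_\e)+\varphi\big(x,D(v_\e-\sigma)_+\big)=\varphi(x,Dv_\e)\rightharpoonup\varphi(x,\nu_F)\mu .
\]
By lower semicontinuity, the lower limits of the two terms on the left are at least $\sigma$ and $1-\sigma$ times the limit on the right. So both converge. The second limit in \eqref{e2} is the case $\varphi=|\xi|$.

Take $Z$, depending on $\e$, from Lemma \ref{L.Z} on a neighbourhood of $\spt(h\psi_\e)$. Testing \eqref{Zdiv} with $h\psi_\e$ gives
\begin{equation}\label{e3}
\int_G\psi_\e\,Z\cdot Dg\,dx\le\int h\,Z\cdot D\psi_\e\,dx+Ct\omega(t)|G| .
\end{equation}
We have $Z\cdot Dg\ge\alpha-C\kappa$ and $|Z|\le C$. If $t_0$ is small, letting $\e\to0$ therefore yields
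\begin{equation}\label{e4}
|G|\le C\int h\,d\mu .
\end{equation}
Next, \eqref{e1}--\eqref{e3} give
\begin{multline}\label{e5}
\int h\big(\varphi(x,D\psi_\e)-Z\cdot D\psi_\e\big)dx\\
\le\int_G\psi_\e\big(\varphi(x,Dg)-Z\cdot Dg\big)dx+Ct\omega(t)|G|+o(1).
\end{multline}
The quantity $\varphi(x,Dg)-Z\cdot Dg$ vanishes if $\kappa=0$. Otherwise it is at most $C(\kappa^2+t^2)$, by \eqref{Zup}. So by \eqref{e4} the right side of \eqref{e5} is at most $C\beta^2\int h\,d\mu+o(1)$. On the left we use \eqref{Zlow}, together with $|Dg\wedge\xi|\le|\xi-D\delta|+\kappa$ for unit $\xi$. We find
\[
\limsup_{\e\to0}\int h\,\frac{|Dg\wedge D\psi_\e|^2}{|D\psi_\e|}\,dx\le C\beta^2\int h\,d\mu .
\]
Finally, $Dg\wedge D\psi_\e=\operatorname{curl}(gD\psi_\e)$ has locally bounded mass and converges to $(\nabla^Fg\wedge\nu_F)\mu$, while $|D\psi_\e|\rightharpoonup\mu$. The inequality $|a|^2/b\ge2Y\cdot a-|Y|^2b$, used with continuous $2$-vector fields $Y$, lets us pass to the limit. Taking the supremum over $Y$ gives \eqref{energy}. \eop

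\begin{remark}\label{R.c}\rm
Suppose instead that $\varphi$ is as in Theorem \ref{T.main}(c), and take $U=\Omega$, $\delta_0=1$ and $\kappa=0$. The proof of Lemma \ref{L.Z} applies with $\calZ=\varphi_\xi(e)$ and with all terms containing $\lambda$ or $L$ deleted. It gives
\[
\dv Z\le0,\qquad Z\cdot\nu=\varphi(\nu),\qquad Z\cdot\xi\le\varphi(\xi)\ \text{ for all }\xi.
\]
By strict convexity, equality in the last relation for a unit vector $\xi$ forces $\xi=\nu$. By compactness, for each $\eta>0$ there is then $C_\eta$ such that $|\xi-\nu|^2\le\eta+C_\eta(\varphi(\xi)-Z\cdot\xi)$ for unit $\xi$. The right side of \eqref{e5} is now $o(1)$. The rest of the proof gives $\int h|\nabla^F\delta|^2d\mu\le\eta\int h\,d\mu$ for every $\eta>0$. Hence $\nabla^F\delta=0$ $\mu$-a.e.\ on $\{\delta<t\}$.
\end{remark}

\begin{lemma}\label{L.DG}
Suppose that the hypotheses of Proposition \ref{P.energy} hold with $t=k$, and that \eqref{iso} holds for $s<k$. Put $\beta^2:=\kappa^2+k\omega(k)$. There is a constant $\theta>0$, depending also on $c_0$, such that $m(k)\le\theta(k/\beta)^N$ implies $g\ge k/2$ on $\partial F$.
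\end{lemma}

\pf Let $s<t\le k$ and $m(s)>0$. By \eqref{iso}, \eqref{coarea}, the Cauchy--Schwarz inequality and \eqref{energy},
\[
\tfrac{c_0}2(t-s)^2m(s)^{1-1/N}\le\int(t-g)_+|\nabla^Fg|\,d\mu\le C\beta k\,m(t).
\]
So the numbers $Y_j:=(\beta/k)^Nm(k/2+2^{-j-1}k)$ satisfy $Y_{j+1}^{1-1/N}\le Cc_0^{-1}4^jY_j$ whenever $Y_{j+1}>0$. If $Y_0$ is small, this forces $Y_1=0$ when $N=1$. When $N\ge2$ it gives $Y_j\to0$, by the usual iteration. Thus $m(k/2)=0$, which is the claim because $\partial F=\spt\mu$. \eop

Taking $\kappa=k/r$ and using Lemma \ref{L.iso}(i), we obtain a local version.

\begin{corollary}\label{C.DG}
Let $H_1$--$H_4$ hold in $U$. There is a constant $\theta_0>0$ with the following property. Let $E\subset F$ be minimizing, $x_0\in\partial F$ and $B(x_0,2r)\subset U$. Let $0<k\le\theta_0\min\{r,1\}$ and $r^2\omega(k)\le k$. Then
\[
\mu\big(\{\delta<k\}\cap B(x_0,r)\big)\le\theta_0r^N\quad\Longrightarrow\quad\delta(x_0)\ge k/2 .
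\]
\end{corollary}

\section{The strong maximum principle}

Throughout this section $H_1$--$H_4$ hold in $U$. Corollary \ref{C.DG} already shows that nested minimizing boundaries cannot meet in a nonempty set of measure zero. We use this to prove a connectedness property, and from it a Poincar\'e inequality.

\begin{lemma}\label{L.conn}
Let $\varphi$ be independent of $x$, and let $F$ be minimizing in $\R^n$. Then $F$ and $\R^n\setminus\overline F$ are connected.
\end{lemma}

\pf It suffices to consider $F$. Suppose that $F$ is the union of disjoint nonempty open sets $G_1$ and $G_2$. Since $\partial G_i\subset\partial F$, both have locally finite perimeter. A point of $\partial^*G_1\cap\partial^*G_2$ would lie on $\partial F$ and be a point of density one for $F$, contrary to (F1). Hence
\[
\varphi(D\chi_F)=\varphi(D\chi_{G_1})+\varphi(D\chi_{G_2}).
\]
By (F3) and subadditivity, each $G_i$ is therefore minimizing.

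By (F2), along some sequence $R_j\to\infty$ the sets $R_j^{-1}G_i$ and $R_j^{-1}F$ converge to minimizing sets $G_i'$ and $F'$. The sets $G_1',G_2'$ are disjoint, their union is $F'$ up to a null set, and $0\in\partial G_i'\subset\partial F'$. As before $\partial^*G_1'\cap\partial^*G_2'=\emptyset$, so $\calH^N(\partial G_1'\cap\partial G_2')=0$.

Apply Corollary \ref{C.DG} to the pair $G_1'\subset\R^n\setminus\overline{G_2'}$, with $x_0=0$, $r=1$ and $\omega(s)=s$. The measure appearing there tends to $0$ as $k\to0$. So $\dist(0,G_1')>0$, a contradiction. \eop

\begin{lemma}\label{L.poin}
For each $\theta>0$ there is $\e>0$, depending only on $\theta$ and the structural constants, with the following property. Let $F$ be minimizing, $r\le\e$ and $B(x,r/\e)\subset U$. Let $\zeta$ be Lipschitz, and suppose that both $\{\zeta\le0\}$ and $\{\zeta\ge1\}$ meet $B(x,r)$ in a set of $\mu$-measure at least $\theta r^N$. Then
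\[
\int_{B(x,r/\e)\cap\{0<\zeta<1\}}|\nabla^F\zeta|\,d\mu\ge\e r^{N-1}.
\]
\end{lemma}

\pf Otherwise there are counterexamples $\varphi_j,F_j,\zeta_j$ with $\e_j\to0$. Translate and rescale so that $x=0$ and $r=1$. By $H_2$, a subsequence of the rescaled integrands converges locally uniformly to a norm $\varphi_0$ that is independent of $x$ and satisfies $H_1$ and $H_4$. By (F2) we may assume that $F_j\to F$, where $F$ is $\varphi_0$-area minimizing in $\R^n$.

Let $T^j$ and $T$ be the boundary currents of $F_j$ and $F$. By \eqref{coarea} there is $s_j\in(0,1)$ such that the restriction $T_1^j$ of $T^j$ to $\{\zeta_j<s_j\}$ has boundary mass at most $\e_j$ in $B(0,1/\e_j)$. Put $T^j_2:=T^j-T^j_1$. By the Federer--Fleming compactness theorem we may assume that $T_i^j\to T_i$, where $T_1,T_2$ are locally integral cycles with $T_1+T_2=T$.

Identify $N$-currents with vector measures through their normals. Passing to a further subsequence, let $m_i$ be the weak limit of the measures $\varphi_j(x,T^j_i)$. By (F2), subadditivity and lower semicontinuity,
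\[
m_1+m_2=\varphi_0(T)\le\varphi_0(T_1)+\varphi_0(T_2),\qquad\varphi_0(T_i)\le m_i .
\]
So equality holds throughout. Since $m_i(\overline{B(0,1)})\ge\alpha\theta$, both $T_i$ are nonzero, and both are supported in $\partial F$.

Now $T_1$ is the boundary of some $w\in BV_{loc}(\R^n;\Z)$ that is locally constant off $\partial F$. By Lemma \ref{L.conn}, $w$ is constant on $F$ and on $\R^n\setminus\overline F$. Hence $T_1=\ell T$ and $T_2=(1-\ell)T$, where $\ell\in\Z$ and $|\ell|+|1-\ell|=1$. So one of $T_1,T_2$ vanishes, a contradiction. \eop

\begin{lemma}\label{L.lip}
There is a constant $\e_1>0$ with the following property. Let $F$ be minimizing, $x_0,x_1\in\partial F$, $0<r:=|x_0-x_1|\le\e_1$ and $B(x_0,r/\e_1)\subset U$. If $\Phi$ is Lipschitz and $|\nabla^F\Phi|\le1$ $\mu$-a.e.\ in this ball, then $|\Phi(x_0)-\Phi(x_1)|\le Cr$.
\end{lemma}

\pf Apply Lemma \ref{L.iso}(i) to $g(y):=|y-x_i|+|\Phi(y)-\Phi(x_i)|$. For $0<s\le r$ we have $m(s)>0$, and by \eqref{coarea}
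\[
2m(s)\ge\int_0^sp\ge c_0\int_0^sm^{1-1/N}.
\]
Integrating this inequality gives $m(r)\ge cr^N$. Thus for $i=0,1$ the set $\{|\Phi-\Phi(x_i)|<r\}\cap B(x_0,2r)$ has measure at least $cr^N$.

We may assume that $D:=\Phi(x_0)-\Phi(x_1)>4r$. Apply Lemma \ref{L.poin} in $B(x_0,2r)$ to $\zeta:=(\Phi-\Phi(x_1)-r)/(D-2r)$. With (F1) this gives $cr^{N-1}\le Cr^N/D$. \eop

The next result is a weak Harnack inequality for $\delta$ on $\partial F$.

\begin{proposition}\label{P.harnack}
There is a constant $\gamma\in(0,1)$ with the following property. Let $E\subset F$ be minimizing, $x_0\in\partial F$ and $B(x_0,r/\gamma)\subset U$, and let
\[
r\le\gamma,\qquad0<k\le\gamma r,\qquad r^2\omega(k)\le\gamma k .
\]
If $\delta(x_0)<\gamma k$, then for every $x_1\in\partial F\cap B(x_0,2r)$ the set $\partial F\cap B(x_1,r)$ contains a point where $\delta<k$.
\end{proposition}

\pf Let $I$ be an integer to be fixed below, and let $\gamma\le2^{-I-1}$ be small. Put $k_i:=2^{-i}k$ for $0\le i\le I$. Then $r^2\omega(k_i)\le k_i$ and $\delta(x_0)<k_i/2$. Corollary \ref{C.DG} gives
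\[
\mu\big(\{\delta<k_i\}\cap B(x_0,r)\big)\ge\theta_0r^N .
\]
Suppose that $\delta\ge k$ on $\partial F\cap B(x_1,r)$. By (F1), $\mu(\{\delta\ge k\}\cap B(x_0,3r))\ge cr^N$. For $i<I$ apply Lemma \ref{L.poin} in $B(x_0,3r)$ to $\zeta=(\delta-k_{i+1})/k_{i+1}$. With $\e$ from that lemma and $R:=3r/\e$, we get
\[
\int_{S_i}|\nabla^F\delta|\,d\mu\ge c\,k_ir^{N-1},\qquad S_i:=B(x_0,R)\cap\{k_{i+1}<\delta<k_i\}.
\]
Next apply Proposition \ref{P.energy} with $\kappa=k_i/R$ and $t=3k_i$; its hypotheses hold if $\gamma$ is small. On $S_i$ we have $t-g\ge k_i$ and $|\nabla^F\delta|\le|\nabla^Fg|+\kappa$. Also $t\omega(t)\le9k_i^2/r^2$. Using (F1) we obtain
\[
\int_{S_i}|\nabla^F\delta|^2\,d\mu\le Ck_i^2r^{N-2}.
\]
By the Cauchy--Schwarz inequality, $\mu(S_i)\ge cr^N$. The sets $S_i$ are disjoint and $\mu(B(x_0,R))\le Cr^N$, so $I\le C$. The constants here do not depend on $I$ or $\gamma$. Fixing $I$ large, and then $\gamma$ small, we reach a contradiction. \eop

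\pfof{Theorem \ref{T.smp}} Take $U=B(x_0,2R)\subset\subset\Omega$. If $\omega(s)/s$ is bounded, replace $\omega$ by a modulus equal to $s\log(1/s)$ near $0$. So we may assume that $\omega(s)/s\to\infty$ as $s\to0$. For small $k_0>0$ put
\[
k_j:=\gamma^jk_0,\qquad r_j:=\sqrt{\gamma k_j/\omega(k_j)} .
\]
The sequence $r_j$ is nonincreasing and tends to $0$. By \eqref{Osg} we have $\sum r_j=\infty$, because
\[
\int_{k_{j+1}}^{k_j}\frac{ds}{\sqrt{s\omega(s)}}\le\sqrt{k_j/\omega(k_j)}\,\log(1/\gamma).
\]
If $k_0$ is small enough, then $r_j\le\gamma$, $k_j\le\gamma r_j$ and $(2+1/\gamma)r_j\le R$ for all $j$.

Let $d_j$ be the distance from the set $\partial F\cap\{\delta<k_j\}$, which contains $x_0$. By Proposition \ref{P.harnack}, for $x\in\partial F\cap B(x_0,R)$,
\begin{equation}\label{chain}
d_{j+1}(x)<2r_j\quad\Longrightarrow\quad d_j(x)<r_j .
\end{equation}
Define
\[
\phi_j:=\min\{r_j,\ (2r_j-d_{j+1})_+\},\qquad\Phi_J:=\phi_0+\dots+\phi_J .
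\]
If $\phi_j(x)>0$ at such a point $x$ and $j\ge1$, then \eqref{chain} shows that $\phi_{j-1}=r_{j-1}$ near $x$. By induction, all earlier terms are constant near $x$. A term that vanishes at $x$ has a minimum there, so its tangential gradient, if it exists, is zero. Thus at $\mu$-a.e.\ point of $B(x_0,R)$ at most one term has nonzero tangential gradient, and $|\nabla^F\Phi_J|\le1$.

By Lemma \ref{L.lip}, there is $r>0$ such that $\Phi_J(x_0)-\Phi_J(x_1)\le Cr$ for all $J$ and all $x_1\in\partial F\cap B(x_0,r)$. Now $\Phi_J(x_0)=r_0+\dots+r_J\to\infty$. If $\delta(x_1)>0$, then $d_{j+1}(x_1)\ge\delta(x_1)-k_{j+1}$, so only finitely many $\phi_j(x_1)$ are nonzero. This is impossible. Hence $\delta=0$ on $\partial F\cap B(x_0,r)$, that is, $\partial F\subset\partial E$ near $x_0$.

The same argument for the complements gives $\partial E\subset\partial F$ near $x_0$. Since $E\subset F$, the normals agree a.e.\ on this common boundary. So $\chi_F-\chi_E$ is constant in a ball about $x_0$, and by (F1) the constant is $0$. \eop

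\section{Uniqueness and continuity}

In this section $\Omega$ is bounded and $\R^n\setminus\Omega$ is connected. We begin with a quantitative separation estimate that does not use $H_4$.

\begin{proposition}\label{P.sep}
Let $H_1$--$H_3$ hold in $U$, let $E\subset F$ be minimizing in $\Omega$, and let $0<k\le t_0$. Suppose that $B(x,4k)\subset U$ for all $x$ in $K:=\{x\in\Omega\setminus F:\delta(x)\le k\}$. If $d_*:=\dist(E,\Omega\setminus F)<k/4$, then
\[
\int_{4d_*}^k\frac{ds}{\omega(s)}\le C_1 .
\]
The constant $C_1$ depends only on the structural constants and on the constant $c_0$ of Lemma \ref{L.iso}(ii).
\end{proposition}

\pf Take $g=\delta$, and let constants depend on $c_0$. We claim that if $t\le k$ and $m(t/4)>0$, then
\begin{equation}\label{decay}
m(t)^{2/N}-m(t/4)^{2/N}\ge c\,\frac t{\omega(t)} .
\end{equation}
Since $m(t/2)>0$, Lemma \ref{L.DG} gives $m(t)^{2/N}\ge ct/\omega(t)$. This proves \eqref{decay} if $m(t/4)\le m(t)/2$. Otherwise we use \eqref{iso}, \eqref{coarea}, the Cauchy--Schwarz inequality and \eqref{energy} to get
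\[
c\,t\,m(t)^{1-1/N}\le\int_{\{t/4<\delta<t/2\}}|\nabla^F\delta|\,d\mu
\le C\big(m(t)-m(t/4)\big)^{1/2}\big(t\omega(t)m(t)\big)^{1/2}.
\]
Hence $m(t)-m(t/4)\ge c\,m(t)^{1-2/N}\,t/\omega(t)$, and \eqref{decay} follows from the mean value theorem.

Put $k_j:=4^{-j}k$, and suppose that $d_*<k_J$. Then some $x\in\Omega\setminus F$ has $\delta(x)<k_J$. The segment from $x$ to a nearest point of $\overline E$ lies in $\Omega$ and meets $\partial F$, so $m(k_J)>0$. Summing \eqref{decay}, we obtain
\[
\int_{k_J}^k\frac{ds}{\omega(s)}\le3\sum_{j<J}\frac{k_j}{\omega(k_j)}\le C\mu(K)^{2/N}\le C_1 .
\]
If $d_*>0$, choose $J$ with $d_*<k_J\le4d_*$. If $d_*=0$, let $J\to\infty$. \eop

\begin{theorem}[Comparison principle for sets]\label{T.sets}
Assume (a), (b) or (c) of Theorem \ref{T.main}. Let $E_1,E_2$ be minimizing in $\Omega$. If the set $\overline{E_1}\cap\overline{\Omega\setminus E_2}$ does not meet $\partial\Omega$, then it is empty.
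\end{theorem}

\pf Suppose first that the sets are nested, and call them $E\subset F$. We may assume $E\ne\emptyset$. The set $K_0:=\overline E\cap\overline{\Omega\setminus F}$ is a compact subset of $\Omega$, equal to $\partial E\cap\partial F$. The compact sets $\overline{\Omega\setminus F}\cap\{\delta\le k\}$ decrease to $K_0$ as $k\to0$. So for small $k$ they lie, together with their $4k$-neighbourhoods, in a fixed open set $U\subset\subset\Omega$.

In case (a), $K_0$ is relatively open in $\partial F$ by Theorem \ref{T.smp}. If it is nonempty, take $g=\dist(\cdot,K_0)$. For small $s>0$ we have $m(s)>0$ and $p(s)=0$, contrary to Lemma \ref{L.iso}(ii). In case (b), Proposition \ref{P.sep} gives $d_*>0$. In case (c), take $g=\delta$. Remark \ref{R.c} gives $p(s)=0$ for a.e.\ small $s$, so $m(s)=0$ by Lemma \ref{L.iso}(ii). In each case $K_0=\emptyset$.

In general, let $G:=E_1\setminus E_2$ and $E:=E_1\cap E_2$, and choose an open $W$ with $G\subset\subset W\subset\subset\Omega$. By minimality,
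\[
P_\varphi(E;W)\ge P_\varphi(E_1;W),\qquad P_\varphi(E_1\cup E_2;W)\ge P_\varphi(E_2;W).
\]
By (F3) both are equalities, so $E$ is minimizing. The nested case shows that $E$ is at positive distance from $\Omega\setminus E_2$, and hence from $G$. Therefore $P_\varphi(E_1;W)=P_\varphi(E;W)+P_\varphi(G;W)$. So $G$ has zero perimeter and is null. Thus $E_1=E$, and the nested case gives the conclusion. \eop

\pfof{Theorem \ref{T.main}} Let $f_1\le f_2$ and $s<t$. By (F3), the sets $E_1:=\{u_1>t\}$ and $E_2:=\{u_2>s\}$ are minimizing. At each $z\in\partial\Omega$ either $f_1(z)<t$ or $f_2(z)>s$. By the definition of $BV_{f_i}(\Omega)$, it follows that $z\notin\overline{E_1}$ or $z\notin\overline{\Omega\setminus E_2}$. Theorem \ref{T.sets} gives
\begin{equation}\label{disj}
\overline{E_1}\cap\overline{\Omega\setminus E_2}=\emptyset .
\end{equation}
Letting $s,t$ range over the rationals, we get $u_1\le u_2$ a.e. Adding constants to $u_2$ gives the stability estimate, and hence uniqueness. Comparison with constants shows that $\min f\le u\le\max f$ for any minimizer $u$.

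Now take $u_1=u_2=u$. Suppose that the essential lower and upper limits of $u$ at some $x\in\Omega$ differ. Choose $s<t$ strictly between them. Then $x$ belongs to the set in \eqref{disj}, which is impossible. So $u$ has a continuous representative in $\Omega$. It extends continuously to $\overline\Omega$ because $u\in BV_f(\Omega)$. \eop

\pfof{Theorem \ref{T.mod}} By Theorem \ref{T.main}(b), $u$ is continuous. In Proposition \ref{P.sep} we may take $U=\Omega$, and $C_1$ is independent of $K$. Since $\omega(s)=s$, the conclusion there is $d_*\ge k/C_2$ with $C_2:=4e^{C_1}$.

Let $u(x)<u(y)$, and put $k:=2C_2|x-y|$. If $k>t_0$, the claim follows from $|u(x)-u(y)|\le2\rho(\operatorname{diam}\Omega)$ by taking $C$ large. So let $k\le t_0$. We show that $u(y)-u(x)\le2\rho(5k)$.

If not, choose $u(x)<s<t<u(y)$ with $t-s>2\rho(5k)$, and let $E:=\{u>t\}$ and $F:=\{u>s\}$. Suppose that some $x'\in\Omega\setminus F$ with $\delta(x')\le k$ satisfies $|x'-z|<4k$ for a point $z\in\partial\Omega$. Then there is $y'\in E$ with $|y'-z|<5k$, and
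\[
t-s\le u(y')-u(x')\le2\rho(5k),
\]
which is false. So Proposition \ref{P.sep} applies, and gives $d_*\ge2|x-y|$. This is impossible, since $y\in E$ and $x\notin F$. \eop

\pfof{Corollary \ref{C.holder}} Here constants may depend on $\varphi$, $\Omega$ and $f$. Conditions $H_1$--$H_3$ hold in $\Omega$ with $\omega(s)=s$, so $u$ is continuous. For $0<\e\le1$, mollification gives $f_\e$ with $|f_\e-f|\le C\e^s$ on $\partial\Omega$ and $\|f_\e\|_{C^2}\le C\e^{s-2}$.

Choose $d_0>0$ such that $d$ is $C^2$ and $\dv\varphi_\xi(x,Dd)\le-c$ in the collar $\{0<d\le d_0\}$. Put
\[
v:=f_\e+A\e^s+A\e^{s-2}d,\qquad X:=\varphi_\xi(x,Dv).
\]
The function $\varphi_\xi$ is homogeneous of degree $0$, and $Dv/(A\e^{s-2})$ is within $C/A$ of $Dd$ in $C^1$. So for large $A$, independent of $\e$, we have $\dv X<0$ in the collar and $v>u$ on its boundary.

Then $w:=(u-v)_+$ has compact support in the collar. Comparing $u$ with $u-w$, we find
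\[
0\ge\int_{\{w>0\}}\big(\varphi(x,Du)-\varphi(x,Dv)\big)\ge\int X\cdot Dw=-\int w\dv X .
\]
Hence $w=0$. The same argument applies to $-u$, so $|u-f_\e|\le C(\e^s+\e^{s-2}d)$ in the collar. For $x$ in the collar and $z\in\partial\Omega$ with $|x-z|\le1$, take $\e^2=|x-z|$. This gives $|u(x)-f(z)|\le C|x-z|^{s/2}$. For other $x$ and $z$ the same bound holds because $u$ is bounded. Theorem \ref{T.mod} completes the proof. \eop

\section{Non-uniqueness}

As in \cite{JMN}, we construct a divergence-free field that calibrates a whole family of functions. Points of $\R^n$ are written $(x',z)\in\R^{n-1}\times\R$.

\medskip
\pfof{Proposition \ref{P.counter}} Define
\[
b(z):=\Big(2\int_0^{z_+}\omega(s)\,ds\Big)^{1/2},\qquad\tau(z):=\int_0^zb(s)\,ds,\qquad q(z):=\int_0^z\frac{ds}{b(s)}\quad(z\ge0\text{ for }q).
\]
By concavity, $b(z)\ge\sqrt{z\omega(z)}$ for $z\ge0$. So $q$ is finite, because \eqref{Osg} fails. For $z>0$ we also have $0\le b'(z)\le\sqrt{\omega(z)/z}$, and the right side is nonincreasing. Hence
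\[
|b(z+h)-b(z)|\le2\sqrt{h\omega(h)}\le C\omega(h)\qquad\text{for }0\le h\le2.
\]
Thus $\tau'=b$ and $(b^2)'=2\omega(z_+)$ both have modulus of continuity $C\omega$ on $[-1,1]$.

Fix a smooth function $\eta\ge0$ on $\R^{n-1}$ that is supported in $\{\frac14<|x'|<\frac12\}$ and positive on $\{|x'|=\frac13\}$. Let $\Lambda(x',t)$ be the smooth positive solution of the transport equation
\[
\partial_t\Lambda+\dv_{x'}(\Lambda D\eta)=0,\qquad\Lambda(\cdot,0)=1 .
\]
Put
\[
J(x',z):=\Lambda(x',\tau(z))\,\big(b(z)D\eta(x'),\,1\big),\qquad a:=|J| .
\]
The field $J$ is continuous, and $\dv J=0$ by the transport equation. The weight
\[
a=\Lambda(x',\tau(z))\sqrt{1+b(z)^2|D\eta|^2}
\]
is a smooth positive function of $x'$, $\tau(z)$ and $b(z)^2$. So $Da$ has modulus $C\omega$ on $\overline\Omega$.

Let $u:=q(z)+\eta(x')$ for $z>0$, and $u:=0$ for $z\le0$. Then $u\in BV(\Omega)$, and $u$ is continuous near $\partial\Omega$. Let $f$ be its boundary value. For $0\le\sigma\le\min\{q(\frac12),\min_{|x'|=1/3}\eta\}$ define
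\[
u_\sigma:=\begin{cases}\max\{u,\sigma\}&\text{if }z>0\text{ and }|x'|<\frac13,\\ u&\text{otherwise.}\end{cases}
\]
These functions agree with $u$ outside $\{|x'|\le\frac13,\ 0\le z\le\frac12\}$, so they belong to $BV_f(\Omega)$. They are pairwise distinct near the origin, and each is discontinuous where $z=0$ and $\eta>0$.

In $\{z>0\}$ the function $u_\sigma$ is locally Lipschitz. Its gradient is a.e.\ either $0$ or $(D\eta,1/b)$, which is a positive multiple of $J$. Across $\{z=0\}$, where $J=e_n$, it jumps upward. Hence $J\cdot Du_\sigma=a|Du_\sigma|$.

If $v\in BV_f(\Omega)$, then $v-u_\sigma$ has zero trace. Mollifying $J$, we see that $\int_\Omega J\cdot D(v-u_\sigma)=0$. Therefore
\[
\int_\Omega a|Dv|\ge\int_\Omega J\cdot Dv=\int_\Omega J\cdot Du_\sigma=\int_\Omega a|Du_\sigma| ,
\]
and every $u_\sigma$ minimizes \eqref{W}. \eop

\end{document}
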